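\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\par\medskip}
\newcommand{\stat}[2]{\par\medskip\noindent #1.- {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.-} }
\newcommand{\fin}{\hfill\rule{0.25cm}{0.25cm}\par\medskip}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\huge Analyticity of CR homeomorphisms}

\bigskip

{\small
\noindent{\bf Abstract.} {\it Every CR homeomorphism between minimal, essentially finite, real analytic CR manifolds is real analytic. The codimension is arbitrary, and the map is not assumed to be differentiable.}

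\medskip

\noindent{\bf R\'esum\'e.} {\it Tout hom\'eomorphisme CR entre vari\'et\'es CR analytiques r\'eelles, minimales et essentiellement finies, de codimension quelconque, est analytique r\'eel.}}

\sect{Version fran\c caise abr\'eg\'ee}

Soit $f:M\to M'$ un hom\'eomorphisme, CR ainsi que son inverse, entre deux sous-vari\'et\'es g\'en\'eriques, minimales et analytiques r\'eelles de $\C^N$. Le th\'eor\`eme A affirme que $f$ se prolonge biholomorphiquement pr\`es de $p$ d\`es que $M'$ est essentiellement finie en $f(p)$. Cette condition est automatique si $M'$ est compacte. Le th\'eor\`eme B ne demande aucune non-d\'eg\'en\'erescence: la vari\'et\'e de Segre de $f(x)$ d\'epend toujours analytiquement de $x\in M$.

\sect{1. Introduction and results.}

We prove a reflection principle for CR homeomorphisms in arbitrary codimension.

Let $M,M'\subset\C^N$ be real analytic generic submanifolds of CR dimension $n\ge1$ and codimension $d\ge1$. Both are assumed {\it minimal}: the sections of the complex tangent bundle $T^c$ and their iterated brackets span the tangent space at every point. A {\it CR homeomorphism} is a homeomorphism $f:M\to M'$ such that the components of $f$ and of $g=f^{-1}$ satisfy the tangential Cauchy--Riemann equations in the sense of distributions.

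Fix $p\in M$ and normal coordinates $Z'=(z',w')\in\C^n\times\C^d$ centered at $p'=f(p)$ (see \cite{BER}). Thus $M'$ is given by
$$w'=\Theta(z',\bar z',\bar w'),\qquad \Theta(z',0,\sigma)=\Theta(0,\chi,\sigma)=\sigma,$$
and the equation $w'=\Theta(z',\chi,\sigma)$ is equivalent to $\sigma=\bar\Theta(\chi,z',w')$. Write
$$f=(F,G),\qquad \bar\Theta(\chi,Z')=w'+\sum_{\alpha\ne0}\lambda_\alpha(Z')\chi^\alpha .$$
The manifold $M'$ is {\it essentially finite} at $p'$ if $0$ is isolated in
$$Y=\{z':\lambda_\alpha(z',0)=0\ \hbox{ for all }\alpha\}.$$
Since $Y\times\{0\}\subset M'$, this holds whenever $M'$ contains no complex curve through $p'$. It also holds at every Levi nondegenerate or finitely nondegenerate point.

Our main result is:

\stat{THEOREM A}{Let $f:M\to M'$ be a CR homeomorphism. If $M'$ is essentially finite at $f(p)$, then $f$ extends biholomorphically to a neighborhood of $p$ in $\C^N$.}

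The following cases were known.
(a) $M,M'$ are strictly pseudoconvex hypersurfaces: Lewy and Pinchuk \cite{Le,Pi} for diffeomorphisms, Pinchuk and Tsyganov \cite{PT} for continuous maps.
(b) $f$ is a $C^\infty$ diffeomorphism: Baouendi, Jacobowitz and Treves \cite{BJT}, combined with \cite{Tu1}. The criterion of Coupet, Pinchuk and Sukhov \cite{CPS} and its extensions \cite{Da,MMZ} also apply to smooth maps only.
(c) $M,M'$ are hypersurfaces without complex curves: Huang \cite{Hu} for $N=2$, Diederich and Pinchuk \cite{DP2} for all $N$. Here $f$ need not be injective.
(d) $f$ and $g$ are H\"older continuous, and $M,M'$ are strictly pseudoconvex with generating Levi forms: Tumanov \cite{Tu2}, under an additional condition on stationary discs. His theorem also gives smoothness for $C^\infty$ manifolds.

Theorem A needs no modulus of continuity, no condition on the Levi form and no restriction on $d$. For $N\geq 3$ it seems to be new even for hypersurfaces, since essentially finite hypersurfaces may contain complex curves. It applies to non-generic CR submanifolds as well (see Section 2). A compact real analytic set contains no complex curve \cite{DF}, so we obtain:

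\stat{COROLLARY}{Every CR homeomorphism between compact minimal real analytic CR submanifolds of complex Euclidean spaces is a real analytic diffeomorphism.}

None of the hypotheses of Theorem A can simply be omitted. For minimality, consider $(x,u)\mapsto(x,u^{1/3})$ on $S^3\times\R$. For injectivity, consider $(x,y)\mapsto(x,h(x))$ on $S^3\times S^5$, where $h:S^3\to S^5$ is a continuous non-smooth CR map \cite{Do}. Thus (c) does not extend to all continuous CR maps in codimension two. For essential finiteness there is an example of the kind considered in \cite{BHR}. The map $(z_1,z_2,w)\mapsto(z_1,z_2+z_1^3/w,w)$ is a CR homeomorphism between the minimal hypersurfaces
$$\im w=|z_1|^2+|wz_2|^2\quad\hbox{and}\quad \im w=|z_1|^2+|wz_2-z_1^3|^2$$
near $0$. It is not analytic at $0$, although both hypersurfaces are strictly pseudoconvex at generic points.

Our second result describes what remains true without nondegeneracy. The {\it reflection function}
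$$\theta(z',x)=\Theta(z',\overline{f(x)}),\qquad x\in M,$$
is the function whose graph, for fixed $x$, is the Segre variety $Q'_{f(x)}$. A priori it is only continuous in $x$.

\stat{THEOREM B}{For every CR homeomorphism $f:M\to M'$ and every $p\in M$, the function $\theta$ is real analytic near $(0,p)$. In particular $G$ and all the $\lambda_\alpha\circ f$ extend holomorphically to a neighborhood of $p$. Moreover $dG(T_pM)=\R^d$.}

For $C^\infty$ diffeomorphisms of hypersurfaces this is due to Merker \cite{Me}.

The proof has three parts. We first find points where $\theta$ is analytic, by reducing the general case to the strictly pseudoconvex one (Sections 3 and 4). We then show that analyticity crosses every non-characteristic hypersurface of $M$ (Section 5). Finally we exclude branching (Sections 6 and 7). The letter $C$ denotes various constants.

\sect{2. Extension to wedges.}

For the standard facts in this section see \cite{BER}. By the Baouendi--Treves theorem, a continuous CR function is locally a uniform limit of holomorphic polynomials. This justifies the chain rule for expressions that depend holomorphically on such functions.

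Let $K$ be a small compact neighborhood of $p$ in $M$ and let $K'=f(K)$. Then $f$ and $g$ extend, as uniform limits of polynomials, to the polynomial hulls $\widehat K$ and $\widehat{K'}$. The extensions are mutually inverse homeomorphisms of these hulls. Let $\rho,\rho'$ be real analytic defining functions of $M,M'$ with values in $\R^d$. By Tumanov's theorem \cite{Tu1}, all continuous CR functions on the interior of $K$ extend holomorphically to a wedge
$$W=\{Z\hbox{ near }p:\ \rho(Z)\in\Gamma\},$$
where $\Gamma$ is an open convex cone. Applying this to reciprocals of polynomials gives $W\subset\widehat K$. Likewise $\widehat{K'}$ contains a wedge $W'$ with cone $\Gamma'$. So $f$ is injective on $W$, and {\it its Jacobian $J=\det f'$ has no zero in $W$}.

If $M,M'$ are not generic, we regard them as generic in their intrinsic complexifications. The same argument shows that these have the same dimension.

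Let $t\mapsto Z(t)$, $t\in\R^m$, $m=2n+d$, be a real analytic parametrization of $M$ with $Z(0)=p$. We identify $t$ with $Z(t)$ when $t$ is real. We extend real analytic objects on $M$, such as $Z(t)$ and $\bar Z(t)$, holomorphically to complex $t$. Call $v\in\R^m$ {\it admissible} if $d\rho_p(i\,dZ_0(v))\in\Gamma$. These vectors form an open cone, invariant under translation by $T^c_pM$. Take a narrow open convex cone $\cC$ about an admissible vector and put
$$\cW=\{t\in\C^m\hbox{ small}:\ \im t\in\cC\}.$$
For $t\in\cW$, the ball of center $Z(t)$ and radius $C^{-1}|\im t|$ lies in $W$. Hence $f(t):=f(Z(t))$ is holomorphic in $\cW$ and continuous up to the edge $\R^m$. The function $\theta(z',t)=\Theta(z',\overline{f(\bar t)})$ has the same properties in the conjugate wedge.

Let $\cA$ be the class of germs of continuous functions on the edge that extend continuously and holomorphically to some wedge about the axis of $\cC$. Such an extension is unique. A holomorphic function of polynomial growth in a wedge, with continuous boundary value, is continuous up to the edge in narrower wedges. So if $u\in\cA$, if $X$ is a real analytic vector field and if $Xu$ is continuous, then $Xu\in\cA$. By the edge-of-the-wedge theorem, {\it a real valued element of $\cA$ is real analytic}.

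Let $L=(L_1,\dots,L_n)$ be a real analytic frame of $T^{1,0}M$. In $\cW$ the matrix $Lf$ has rank $n$. Put $D=\det LF$. Where $D\neq0$, let $\Lambda_1,\dots,\Lambda_n$ be the linear combinations of the $L_j$ with $\Lambda_jF_k=\delta_{jk}$, and set
$$c_\alpha=\Lambda^\alpha G/\alpha!\,,\qquad c=LG\,(LF)^{-1}.$$
The $c_\alpha(t)$ are the Taylor coefficients of $G$ as a function of $F$ on the integral manifold of $L$ through $t$. So $|c_\alpha|\le C^{|\alpha|+1}$ on compact subsets of $\cW\cap\{D\ne0\}$. By induction on $|\alpha|$, the function $D^{2|\alpha|}c_\alpha$ is holomorphic in $\cW$.

The form $\omega=i\rho_Z(Z(t),\bar Z(t))\,dZ(t)$ has rank $d$. On the edge it is real, with kernel $T^cM$. The form $dG-c\,dF$ is a combination of the $dZ_j$ and annihilates $L$. Hence there is a $d\times d$ matrix $a$ with
\begin{equation}\label{a}
dG-c\,dF=a\,\omega,\qquad J=u_0\,D\det a,
\end{equation}
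where $u_0$ is holomorphic and nonzero near $t=0$. The second identity is the block formula for determinants.

We call a point $q$ of the edge {\it regular} if $\theta$ is real analytic near $(F(q),q)$ and the matrix $\theta_t$ has rank $d$ there. The regular points form an open set, which does not depend on the coordinates. Indeed, the first condition says that $\{(x,Z'):Z'\in Q'_{f(x)}\}$ is a real analytic manifold near $(q,f(q))$ that projects submersively to $M$. Its tangent space then defines a linear map $T_qM\to\C^N/T^c_{f(q)}M'$, which in coordinates is $\dot t\mapsto(0,\theta_t\dot t)$. Put
$$\Pi_q=\{\dot w\in\C^d:(0,\dot w)\in T_{f(q)}M'\}.$$
This real subspace depends continuously on $q$, and $\Pi_p=\R^d$.

\stat{LEMMA 1}{Suppose that $\theta$ is real analytic near $(F(q),q)$.

(i) In $\cW$ near $q$ we have $D\ne0$, $\ c_\alpha=\partial^\alpha_{z'}\theta(F,t)/\alpha!$ and $a\,\omega=\theta_t(F,t)\,dt$. In particular $a$ and the $c_\alpha$ are continuous up to the edge, and $|c_\alpha|\le C^{|\alpha|+1}$.

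(ii) $a(q)\R^d\subset\Pi_q$.

(iii) The point $q$ is regular if and only if $\det a(q)\ne0$. Regular points are dense near $q$.}

\pf (i) We have $L\theta=0$ for fixed $z'$, because $L\bar f=0$. The identity $G=\theta(F,t)$ holds on the edge, hence in $\cW$ near $q$. Therefore $LG=\theta_{z'}LF$. As $Lf$ has rank $n$, we get $D\neq0$. Applying $\Lambda^\alpha$ and $d$ to the same identity gives the formulas.

(ii) The assertion is that the linear map described above takes its values in $TM'/T^cM'$. We may check it in normal coordinates centered at $f(q)$. There $\bar G=\theta(0,t)$ is analytic and $\theta(z',q)=0$. So
$$G=\theta(F,t)=\theta_t(0,q)(t-q)+o(|t-q|).$$
Thus $dG=\theta_t\,dt=d\bar G$ at $q$, and $\theta_t(0,q)$ is real.

(iii) The first statement follows from (i). By (\ref{a}), $\det a$ has no zero in $\cW$ near $q$, so it cannot vanish on an open piece of the edge. \fin

\sect{3. Strictly pseudoconvex manifolds.}

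In this section $M$ and $M'$ are also {\it strictly pseudoconvex}: at each point some conormal has a positive definite Levi form. We can then choose the components $\rho_1,\dots,\rho_d$ strictly plurisubharmonic. Let $H_j(Z,t)$ be the Levi polynomial of $\rho_j$ at $Z(t)$, extended holomorphically in $t$. Then $H_j(Z(t),t)=0$. If $K$ is small and $t$ is real and small, $\re H_j(\cdot,t)\le0$ on $K$, and hence on $\widehat K$.

Consider in $\cW$ the holomorphic $d\times N$ matrix of rank $d$
$$\eta=\rho_Z(Z(t),\bar Z(t))\,f'(Z(t))^{-1}=(b',b),$$
where $b$ is the $d\times d$ block. Denote the rows of $\eta$ by $\eta_j$. Since $\eta\,Lf=0$, we have $D\ne0$ and $c=-b^{-1}b'$ wherever $\det b\ne0$.

The next lemma is of Julia type. The idea of transporting by $f$ an inequality that comes from pseudoconvexity is taken from \cite{Tu2}. We use translations into a wedge in place of extremal discs. A function on a half-disc is said to be $H^r$ {\it near} a real point if it is of Hardy class $H^r$ on some half-disc centered there.

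\stat{LEMMA 2}{Let $\tau\in\R^m$ be small, $v\in\cC$, and $t=\tau+\zeta v$ with $\zeta$ small, $\im\zeta>0$. As a function of $\zeta$, the matrix $\eta$ is $H^r$ near each real point, for every $r<\infty$. For almost every real $\zeta$, $\re\eta$ vanishes on $T_{f(t)}M'$.}

\pf Let $e\in\C^N$ and let $I=[x_1,x_2]$ be a short interval such that $d\rho'_{f(t)}(e)\in\Gamma'$ for $\zeta\in I$. Let $T$ be the triangle in the upper half-plane with base $I$ and base angles $\pi/8$. Let $\varpi$ be the harmonic measure in $T$ of the two upper sides, and put
$$\mu(\zeta)=\exp\big(-(\zeta-x_1)^{-2}-(\zeta-x_2)^{-2}\big).$$
We claim that
\begin{equation}\label{julia}
\re(\mu\,\eta_je)\le C\varpi\quad\hbox{in }T.
\end{equation}

Write $y=\im\zeta$. By the Cauchy estimates, $|f'|\le C/y$ and $|f''|\le C/y^2$ on a ball of radius $y/C$ about $Z(t)$. So $(\zeta-x_k)^NJ$ is bounded and has no zero in the sector $\pi/16<\arg(\zeta-x_k)<15\pi/16$ near $x_k$. Harnack's inequality in this sector gives $|J|\ge\exp(-Cy^{-8/7})$ on the upper sides of $T$. By the inverse function theorem, at points of these sides $f(W)$ contains the ball of center $f(t)$ and radius $\exp(-Cy^{-8/7})$. The map $g$ is holomorphic and bounded on this ball. On the other hand $|\mu|\le\exp(-C^{-1}y^{-2})$ on the upper sides. For small $s>0$ put
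$$\psi_s(\zeta)=f(t)+s\mu(\zeta)e.$$
On the upper sides we then have $\psi_s\in f(W)$ and, by the Schwarz lemma, $|g(\psi_s)-Z(t)|\le Cs$. On the base $\mu\ge0$, so there $\psi_s\in W'\cup K'$.

Thus $\psi_s(\partial T)\subset\widehat{K'}$, and hence $\psi_s(\overline T)\subset\widehat{K'}$. The function $h_s=H_j(g(\psi_s),t)$ is therefore holomorphic in $T$ and continuous on $\overline T$. It satisfies $\re h_s\le0$ on the base and $|h_s|\le Cs$ on the upper sides. So $\re h_s\le Cs\varpi$. At interior points $h_s/s\to\mu\,\eta_je$ as $s\to0$. This proves (\ref{julia}).

Fix a real point, corresponding to $t=t_0$. Take $e\in iT_{f(t_0)}M'$ with $d\rho'_{f(t_0)}(e)\in\Gamma'$. Such vectors span $\C^N$ over $\C$. Given $\varepsilon>0$, we can apply (\ref{julia}) to the two vectors $\exp(\pm i(\pi/2-\varepsilon))\,e$ on a short interval about this point. Then $\mu\,\eta_je$ takes its values in a sector of opening $2\varepsilon$, so it is $H^r$ for $r<\pi/(2\varepsilon)$. This proves the first assertion.

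Now apply (\ref{julia}) to a countable dense set of vectors $e$ and to intervals with rational endpoints. At almost every real point we get $\re\eta_je\le0$ whenever $d\rho'_{f(t)}(e)\in\Gamma'$. This set of vectors is invariant under translation by $T_{f(t)}M'$, which gives the second assertion. \fin

\stat{PROPOSITION 3}{A CR homeomorphism between minimal strictly pseudoconvex real analytic CR submanifolds is real analytic on a dense open set.}

\pf The space $T^c_{f(t)}M'$ is the graph of the continuous matrix $\kappa(t)=\Theta_{z'}(F(t),\overline{f(t)})$. Work on a half-disc as in Lemma 2. At almost every real point, $b'=-b\kappa$ and $b\,\Pi_t\subset i\R^d$.

By the first relation, $\det b\not\equiv0$. Otherwise all maximal minors of $\eta$ would have zero boundary values, and so would vanish. By the second, $\exp(i\phi)\det b$ is real almost everywhere, for some continuous real function $\phi$. Locally choose a holomorphic $\Phi$ whose imaginary part is the Poisson integral of $\phi$. By Zygmund's theorem \cite[Ch.~III]{Ga}, $\exp(\pm\Phi)$ is $H^r$ for all $r<\infty$. So $\exp(\Phi)\det b$ is $H^1$ with real boundary values, and it extends holomorphically across the real axis. Near any real point outside its discrete set of zeros, $\det b\ne0$ and $c=-b^{-1}b'$ is $H^1$ with boundary value $\kappa$. Hence $c$ is continuous up to the axis near such a point.

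For $x\in\mathbb Q$ small and $k\in\mathbb N$, consider the set of $(\tau,v)$ such that
$$|LG\cdot u|\le k\,|LF\cdot u|\quad\hbox{at }\tau+(x+iy)v,\quad\hbox{for all }u\in\C^n,\ 0<y<1/k.$$
These sets are closed, and we have just shown that they cover the parameter space. By Baire's theorem one of them has an interior point. So $c$ is holomorphic and bounded in a wedge whose edge is an open subset of $M$, as close to $p$ as we wish. Its boundary value is $\kappa$. Thus $f,\kappa\in\cA$, where $\cA$ now refers to this wedge.

The Levi form of $M'$ is nondegenerate, so the real analytic manifold $\{(Z',\Theta_{z'}(z',\bar Z')):Z'\in M'\}$ is totally real, as in Webster \cite{We}. On it, $\re Z'$ and $\im Z'$ are restrictions of holomorphic functions. Hence $\re f$ and $\im f$ belong to $\cA$, and so are real analytic. \fin

\sect{4. Refinement of CR structures.}

Let $\varphi:X\to X'$ be a CR homeomorphism between real analytic generic submanifolds, not necessarily minimal. To {\it shrink} means to replace $X$ by a nonempty open subset, and $X'$ by its image.

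Let $\cL_x$ be the vector valued Levi form of $X$ at $x$. The Hermitian tensors
$$\sum_jL_j\otimes\bar L_j,\qquad L_j\in T^{1,0}_xX,\qquad \sum_j\cL_x(L_j,\bar L_j)=0,$$
form a convex cone. Let $E_x(X)$ be the range of an element of maximal rank in this cone. It contains the range of every other element. If $E_x(X)=0$ and $T^{1,0}_xX\ne0$, then $0$ is not in the convex hull of $\{\cL_x(L,\bar L):|L|=1\}$. By the separation theorem, $X$ is then strictly pseudoconvex at $x$. The use of these directions and of the operator $P$ below comes from the theory of weak pseudoconcavity \cite{HN,AHNP}.

Let $E\subset T^{1,0}X$ and $E'\subset T^{1,0}X'$ be real analytic subbundles. We say that $\varphi$ {\it exchanges} $E$ and $E'$ if, for every real analytic frame $(L_j)$ of $E$, the distributions $L_j\varphi$ are continuous and form a basis of $E'_{\varphi(x)}$ at each $x$, and if the same holds for $\varphi^{-1}$ with $E$ and $E'$ interchanged.

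\stat{LEMMA 4}{After shrinking, the following hold.

(i) $E(X)$ and $E(X')$ are real analytic subbundles, and $\varphi$ exchanges them.

(ii) If they are zero, $\varphi$ exchanges $T^{1,0}X$ and $T^{1,0}X'$.}

\pf We begin with a remark. Suppose that $X$ is foliated and that $\varphi$ is smooth on a dense open subset of each leaf. In a foliation chart, take a countable basis of balls $B$ in the leaf variables, and $k\in\mathbb N$. The set of plaques on which $\|\varphi\|_{C^{2,1}(B)}\le k$ is closed, and these sets cover all plaques. By the theorems of Baire and Ascoli, after shrinking, the derivatives of $\varphi$ of order $\le2$ along the leaves exist and are continuous on $X$.

(i) In local frames, a tensor of maximal rank can be chosen as a semialgebraic function of $\cL_x$. This function is analytic and of constant rank on each stratum of a finite stratification. After shrinking, $\cL_x$ stays in one stratum. So $E(X)$ has a real analytic frame $L_1,\dots,L_k$ with
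$$\sum_j[L_j,\bar L_j]=L_0-\bar L_0$$
for some $(1,0)$ field $L_0$. The real operator
$$P=\sum_j(L_j\bar L_j+\bar L_jL_j)+L_0+\bar L_0$$
annihilates holomorphic polynomials. After shrinking, the Lie algebra generated by $\re L_0$ and by $\re L_j,\im L_j$ ($j\geq1$) has constant rank and defines a foliation. On each leaf $P$ is a sum of squares of vector fields plus a vector field, and these fields satisfy the bracket condition. So $P$ is hypoelliptic on the leaf, by H\"ormander's theorem \cite{Ho}. By polynomial approximation $P\varphi=0$ and $\bar L_j\varphi=0$ on each leaf. Thus $\varphi$ is smooth on the leaves and the remark applies. We do the same for $\varphi^{-1}$.

Let $r$ be any real defining function of $X'$. Apply $L_j$ and $P$ to $r(\varphi,\bar\varphi)=0$. This gives
$$\partial r(L_j\varphi)=0,\qquad \sum_j\partial\bar\partial r(L_j\varphi,\overline{L_j\varphi})=0.$$
So $L_j\varphi\in E(X')$. A smooth curve tangent to $\re E(X)$ is therefore mapped to a $C^1$ curve in a leaf of $X'$, and $\varphi^{-1}$ is $C^1$ on that leaf. By the chain rule, $d\varphi$ is injective on $E(X)$. By symmetry it maps $E(X)$ onto $E(X')$.

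(ii) After shrinking, $X$ and $X'$ are foliated by their CR orbits. A real first integral of the foliation of $X'$ is a CR function. Its composition with $\varphi$ is real and CR, hence constant on orbits. The same holds for $\varphi^{-1}$. So $\varphi$ induces local CR homeomorphisms between orbits. If the orbits are points, there is nothing to prove. Otherwise they are minimal and have $E=0$, so they are strictly pseudoconvex. By Proposition 3 the remark applies to $\varphi$ and $\varphi^{-1}$, and the chain rule concludes the proof. \fin

\stat{PROPOSITION 5}{The regular points of any CR homeomorphism $f:M\to M'$ are dense in $M$.}

\pf We work in an arbitrarily small piece of the edge of $\cW$.

(a) A {\it refinement} consists of a nonempty open set $U$ and real analytic integrable subbundles $\cV\subset T^{0,1}M|_U$ and $\cV'\subset T^{0,1}M'|_{f(U)}$ such that:
\begin{itemize}
\item $f$ is a CR homeomorphism from $X=(U,\cV)$ to $X'=(f(U),\cV')$;
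\item $u\circ f\in\cA$ for every germ $u$ of a real analytic CR function on $X'$.
\end{itemize}
The original structures form a refinement. Choose one for which the sum of the ranks of $\cV$ and $\cV'$ is least. Shrinking preserves this property. Since $X$ and $X'$ are real analytic, we can realize them locally as generic submanifolds.

Suppose that $f$ exchanges subbundles $E\subset T^{1,0}X$ and $E'\subset T^{1,0}X'$. We claim that, after shrinking, both have frames whose coefficients are CR functions. Write their fibres as graphs of real analytic matrices $\gamma,\gamma'$. Let $(L_j)$ be the frame of $E$ with coefficient matrix $(I,\gamma)$. After shrinking,
$$\cV_1=\{\bar L\in\cV:\bar L\gamma=0\},\qquad \cV'_1=\{\bar L\in\cV':\bar L\gamma'=0\}$$
have constant rank. They are the CR structures of the graphs of $\gamma$ and $\gamma'$. In particular the real analytic CR functions for $\cV'_1$ are the holomorphic functions of $\gamma'$ and of the coordinates of $X'$.

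For a holomorphic polynomial $u$, the function $L_ju$ is annihilated by $\cV_1$. By approximation, so is the continuous function $L_jf$. Moreover $L_jf\in\cA$. Since the $L_jf$ span $E'$, the matrix $\gamma'\circ f$ is a holomorphic function of them. So $\gamma'\circ f$ belongs to $\cA$ and is annihilated by $\cV_1$. In the same way $\gamma\circ g$ is annihilated by $\cV'_1$. Thus $(\cV_1,\cV'_1)$ is a refinement. By our choice $\cV_1=\cV$ and $\cV'_1=\cV'$, so $\gamma$ and $\gamma'$ are CR. This proves the claim.

(b) By Lemma 4 (i), the claim applies to $E(X)$ and $E(X')$. A $(1,0)$ field with CR coefficients commutes with its conjugate, so it lies in $E(X)$. This applies to the brackets $[L_i,L_j]$, which therefore vanish, by the normalization $(I,\gamma)$. So the $L_j$ extend to commuting holomorphic vector fields. Straightening them, as in \cite{Fr}, we obtain locally
$$X=X_0\times\C^k,\qquad X'=X'_0\times\C^k,\qquad E(X_0)=E(X'_0)=0.$$
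Since $f$ exchanges $E(X)$ and $E(X')$, it induces a CR homeomorphism $f_0:X_0\to X_0'$.

By Lemma 4 (ii), $f_0$ exchanges $T^{1,0}X_0$ and $T^{1,0}X'_0$. Repeat the argument of (a) for these two bundles, with $L_jf_0$ in place of $L_jf$ and with $\gamma,\gamma'$ regarded as functions on $X,X'$. It shows that $T^{1,0}X'_0$ has a frame with CR coefficients. Hence $T^{1,0}X_0'=E(X_0')=0$, that is, $X'_0$ is totally real.

Real analytic real coordinates $r'$ on $X'_0$ are now CR functions on $X'$. So $r'\circ f$ is real valued and belongs to $\cA$; it is therefore real analytic. The level sets of $r'$ are complex submanifolds of $M'$, because $\cV'\subset T^{0,1}M'$.

(c) We return to the original CR structures. By (b), on some open subset of $M$ there is a real analytic family of complex manifolds $V_x\subset M'$ with $f(x)\in V_x$. The rest of the argument is modeled on the use of the transcendence degree in \cite{CPS}. Among all such families, on all open subsets, choose one of least dimension. Write $V_x$ as a graph $Z'=\Psi(\sigma,x)$, where $\sigma$ consists of some of the coordinates $Z'$. Then $f(x)=\Psi(\sigma(x),x)$ with $\sigma(x)$ continuous and CR.

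For each $(0,1)$ field $\bar L$ of a real analytic frame on $M$ we get $(\bar L\Psi)(\sigma(x),x)=0$. Suppose that $\bar L\Psi\not\equiv0$. Then some $\sigma$-derivative of one of its components vanishes on the graph of $\sigma(x)$ and has nonzero $\sigma$-gradient at a point of this graph. Its zero set cuts out a family of smaller dimension, a contradiction. So $\Psi$ is CR in $x$, and extends to a holomorphic function $\Psi(\sigma,Z)$.

Put $\theta^\nu(z',t)=\Theta(z',\bar\Psi(\nu,\bar Z(t)))$. Complexifying the inclusion $V_x\subset M'$ shows that $\Psi(\sigma,Z(t))$ lies on the graph of $\theta^\nu(\cdot,t)$, for independent $\sigma,\nu$ and complex $t$. In particular $G=\theta^\nu(F,t)$ in $\cW$ near our open set. Also $L\theta^\nu=0$. As in Lemma 1 (i), the Taylor coefficients of $\theta^\nu(\cdot,t)$ at $F(t)$ are the $c_\alpha(t)$. So $\theta^\nu$ does not depend on $\nu$. Taking $\nu=\overline{\sigma(t)}$ for real $t$, we find that $\theta=\theta^\nu$ is real analytic. Lemma 1 (iii) concludes the proof. \fin

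\sect{5. Propagation of analyticity.}

We use two classical estimates. The first is the two-constants theorem. Let $\Omega$ be a ball about $0$ in $\C^l$ and $\Sigma\subset\Omega$ a real $l$-dimensional cube with a vertex at $0$. For each $\varepsilon>0$ there is a neighborhood of $0$ on which
$$|h|\le(\sup\nolimits_\Sigma|h|)^{1-\varepsilon}(\sup\nolimits_\Omega|h|)^{\varepsilon}$$
for all bounded holomorphic $h$. The same holds for a half-disc centered at $0$ and its diameter. The second follows from the Schwarz--Pick lemma: a holomorphic function on an upper half-disc centered at $0$, with values in a sector of opening $2\varepsilon$, is $O(y^{-2\varepsilon/\pi})$ at the points $iy$.

\stat{PROPOSITION 6}{Suppose that every small real $t\ne0$ with $t_1\ge0$ is regular, and that the hyperplane $\{t_1=0\}$ does not contain $T^c_pM$. Then $p$ is regular.}

\pf The hyperplane is transverse to $T^c_pM$. So it contains admissible vectors, and the restriction of $\omega$ to it has rank $d$. Choose $\cC$ about such a vector, and a closed ball $V$ of the hyperplane contained in $\cC$. Fix $R>0$ such that $\Theta$ is holomorphic and bounded for $|z'|<2R$ (maximum norm) and small values of its other arguments. We work where $|F|<R/16$. Until step (d), $\tau$ denotes a small real vector with $\tau_1>0$.

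The function
$$\beta=u_0D/J=1/\det a$$
is holomorphic in $\cW$ and has the same zeros as $D$. By Lemma 1 it extends continuously, with nonzero values, to regular points $q$. Also $a(q)\R^d=\Pi_q$ tends to $\R^d$ as $q\to0$, so $\arg\beta(q)\to0$ modulo $\pi$.

For $v\in V$ put $\beta_\tau(\zeta)=\beta(\tau+\zeta v)$ and $\beta_0(\zeta)=\beta(\zeta v)$ on the half-disc $|\zeta|<\delta$, $\im\zeta>0$. Given $0<\varepsilon\leq\pi/4$, for small $\delta$ and $\tau$ and a suitable sign we have
\begin{equation}\label{arg}
|\arg(\pm\beta_\tau)|\le\varepsilon\quad\hbox{on }[-\delta,\delta].
\end{equation}
On the closed semicircle $\beta_\tau\to\beta_0$ uniformly as $\tau\to0$, since the points $\pm\delta v$ are regular.

(a) {\it Extension along lines through $p$.} Fix $v\in V$ and choose $\delta$ so that (\ref{arg}) holds and $\beta_0$ has no zero on the semicircle. By the argument principle, the number of zeros $\zeta_j$ of $\beta_\tau$ in the half-disc stays bounded as $\tau\to0$. Let $B_\tau=\prod(\zeta-\zeta_j)/(\zeta-\bar\zeta_j)$, with multiplicities. The functions $B_\tau^{2|\alpha|}c_\alpha(\tau+\zeta v)$ are holomorphic in the half-disc and continuous on its closure. By Lemma 1 they are bounded by $C^{|\alpha|+1}$ on the semicircle and by $CR^{-|\alpha|}$ on the diameter, uniformly in $\tau$. So there is $\delta_1>0$, independent of $\tau$ and $\alpha$, such that
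\begin{equation}\label{jets}
|B_\tau(\zeta)|^{2|\alpha|}\,|c_\alpha(\tau+\zeta v)|\le C(2/R)^{|\alpha|}\qquad(|\zeta|<\delta_1,\ \im\zeta\ge0).
\end{equation}

Let $\tau\to0$ along a sequence for which the zeros converge. In the open half-plane $B_\tau$ tends to a finite Blaschke product, whose modulus tends to $1$ at $0$. Hence $|c_\alpha(\zeta v)|\le C(4/R)^{|\alpha|}$ near $\zeta=0$. The series
\begin{equation}\label{series}
\sum_\alpha c_\alpha(t)\,(z'-F(t))^\alpha
\end{equation}
therefore converges uniformly for $|z'|<R/16$ and $t=\zeta v$, with $\zeta$ small in the upper half-plane. At real $\zeta\ne0$ its boundary value is $\theta(z',\zeta v)$, which extends holomorphically to the lower half-disc. Together the two functions form a bounded holomorphic function $\theta^v(z',\zeta)$ for $\zeta$ in a punctured disc. It extends to $\zeta=0$, where it equals $\Theta(z',0,0)=0$. So
\begin{equation}\label{lines}
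\theta^v(z',\zeta)=O(|\zeta|),\qquad G(iyv)=\theta^v(F(iyv),iy)=O(y).
\end{equation}

(b) {\it A lower bound for $\beta$.} By (\ref{lines}) and Baire's theorem, $|G(iyu)|\le Cy$ uniformly for $u$ in some smaller ball $V_1\subset V$. From now on $v$ is the center of $V_1$. Consider
$$h_y(u)=G(iyu)-\theta^v(F(iyu),iy)$$
for complex $u$ near $v$ with $u_1=0$. These functions are holomorphic and uniformly bounded on a fixed ball, and $|h_y|\le Cy$ on $V_1$. The two-constants theorem and the Cauchy estimates give $|dh_y(v)|\le C_\varepsilon y^{1-\varepsilon}$ for every $\varepsilon>0$. By (\ref{series}) and (\ref{a}), $dh_y(v)$ is the restriction to $\{t_1=0\}$ of the form $iy\,a\,\omega$ at the point $iyv$. Hence $|a(iyv)|\le C_\varepsilon y^{-\varepsilon}$ where $D\ne0$. Taking $\varepsilon=1/(2d)$ we get, for all small $y$ by continuity,
\begin{equation}\label{lower}
|\beta_0(iy)|\ge C^{-1}y^{1/2}.
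\end{equation}

(c) {\it No zero approaches $p$.} Suppose that $\beta_\tau(\zeta_\tau)=0$ along a sequence with $\tau\to0$ and $\zeta_\tau\to0$. The holomorphic functions
$$\frac{\beta_\tau(\zeta)}{(\zeta-\zeta_\tau)(\zeta-\bar\zeta_\tau)}$$
satisfy (\ref{arg}) with $\varepsilon=\pi/4$, because the denominator is positive on $\R$. They are uniformly bounded on the semicircle. By the maximum principle they take their values, up to sign, in a fixed translate of the sector $|\arg|\le\pi/4$. So does their limit $\beta_0/\zeta^2$. Thus $|\beta_0(iy)|\le Cy^{3/2}$, which contradicts (\ref{lower}).

We can therefore choose $\delta$ in (a) so that $B_\tau=1$ for all small $\tau$. By (\ref{jets}) and (\ref{series}), the functions $\theta(z',\tau+\zeta v)$ then extend holomorphically, with a uniform bound, to $|z'|<R/16$, $|\zeta|<\delta_1$.

(d) {\it Analyticity of $\theta$.} Let $e_k(z',\tau)$ be the Taylor coefficients of $\zeta\mapsto\theta(z',\tau+\zeta v)$ at $\zeta_0=-i\delta_1/4$. The point $\zeta_0v$ lies in the conjugate wedge. So the $e_k$ are holomorphic for complex $\tau$ in a fixed ball about $0$, and $|e_k|\le C^{k+1}$ there. For real $\tau$ with $\tau_1>0$, step (c) gives $|e_k|\le C(3\delta_1/4)^{-k}$. By the two-constants theorem, $|e_k|\le C(\delta_1/2)^{-k}$ for all complex $\tau$ near $0$. The Taylor series thus converges near $\zeta=0$, and $\theta$ is real analytic near $(0,p)$.

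(e) {\it The rank condition.} Now $G$ and the $\lambda_\alpha\circ f$ are analytic and vanish at $t=0$. So $\lambda_\alpha(F(t),0)=O(|t|)$ in $\cW$. Finitely many $\lambda_\alpha$ define $Y$ near $0$, and the \L ojasiewicz inequality gives $\operatorname{dist}(F(t),Y)\le C|t|^\gamma$ for some $\gamma\in(0,1]$.

Let $z'\in Y$. Then $\bar\Theta(\chi,z',0)\equiv0$, which is equivalent to $\Theta(z',\chi,0)\equiv0$. Since also $\Theta(z',0,\sigma)=\sigma$, we get $\Theta(z',\chi,\sigma)=\sigma+O(|\chi||\sigma|)$. For real $t$ this gives $\theta(z',t)=\overline{G(t)}+o(|t|)$. So $\theta_t(z',0)=\theta_t(0,0)$ for $z'\in Y$. By Lemma 1 (i) it follows that
$$a(t)=a(0)+O(|t|^\gamma)\quad\hbox{in }\cW.$$

If $\det a(0)=0$, then $|\beta_0(iy)|\ge C^{-1}y^{-\gamma}$. But apply the maximum principle to $\beta_\tau$ itself, as in (c). For any $\varepsilon>0$, on a small enough half-disc, $\beta_0$ takes its values in a sector of opening $2\varepsilon$. So $\beta_0(iy)=O(y^{-2\varepsilon/\pi})$, a contradiction for small $\varepsilon$. Hence $\det a(0)\neq0$ and $p$ is regular. \fin

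\sect{6. Critical values of finite maps.}

When $M'$ is essentially finite, Theorem B shows that $f$ extends as a finite holomorphic correspondence. For hypersurfaces of finite type, the passage from a correspondence to a map is treated in \cite{DP1}. In arbitrary codimension we use monodromy and the following lemma, which is close to known results of L\^e and Teissier on discriminants.

\stat{LEMMA 7}{Let $\pi(z,w)=(h(z,w),w)$ be a finite holomorphic germ from $(\C^n\times\C^d,0)$ to itself. The tangent cone at $0$ of its set of critical values does not contain $\C^n\times\{0\}$.}

\pf At each critical point there are row vectors $\mu,\nu$ with $\mu\,dh+\nu\,dw=0$ and $|\mu|=1$. Necessarily $|\nu|\le C$.

Take a resolution of the critical set on which the components of $\pi$ generate a locally monomial ideal. Locally $\pi=\mathfrak m\,\tilde\pi$, where $\mathfrak m$ is a monomial and $\tilde\pi\ne0$. The map $[\tilde\pi]$ sends the divisor $\{\mathfrak m=0\}$ onto the projectivized tangent cone in question. Suppose that this contains $\mathbb P=\mathbb P(\C^n\times\{0\})$. By Sard's theorem, some stratum of the divisor contains a germ of submanifold $(T,x)$ which $[\tilde\pi]$ maps biholomorphically onto a germ of $\mathbb P$.

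Choose coordinates $u$ at $x$ in which $\mathfrak m=u_1^{k_1}\cdots u_l^{k_l}$, all $k_j>0$, and the stratum is $\{u_1=\dots=u_l=0\}$. Consider the vector field $u_1\partial/\partial u_1$ and the constant vector fields tangent to $T$ at $x$. For these fields $\xi$, the vectors $\xi\pi/\mathfrak m$ tend at $x$ to $k_1\tilde\pi(x)$ and to $\xi\tilde\pi(x)$ respectively. These limits span $\C^n\times\{0\}$. They are annihilated by a limit of the covectors $(\mu,\nu)$. This contradicts $|\mu|=1$. \fin

\sect{7. Proofs of the theorems.}

\noindent Proof of Theorem B.- We may assume that $M$ is connected. By minimality it is then a single orbit of the sections of $T^cM$. Let $S$ be the closed set of non-regular points. By Proposition 5, $S\ne M$. Suppose that $S\ne\emptyset$.

Bony's theorem \cite{Bo} states that a closed set is invariant under a smooth vector field, provided the field is tangent, at each point of contact, to every sphere that touches the set from outside. Since $S$ is not invariant under all sections of $T^cM$, there is a real analytic chart and an open ball disjoint from $S$, with a boundary point $q\in S$ at which the tangent hyperplane does not contain $T^c_qM$. Replace the ball by a smaller one tangent to it at $q$, and straighten its boundary. The hypotheses of Proposition 6 now hold at $q$. So $q$ is regular, a contradiction.

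Thus every point is regular. The functions $G$ and $\lambda_\alpha\circ f$ are real analytic and CR, so they extend holomorphically. By the proof of Lemma 1 (ii), $dG=\theta_t\,dt$ at $p$, and this form is real of rank $d$. \fin

\noindent Proof of Theorem A.- (a) The ideal generated by the components of the $\lambda_\alpha(z',0)$ has an isolated zero. So $n$ generic linear combinations of finitely many generators form a reduction of it. Let $h'(z',w')$ be the corresponding combinations of the components of the $\lambda_\alpha(z',w')$. Every element of the ideal is then $O(|h'(z',0)|)$. The germ $\pi'=(h',w')$ is finite, and $|\bar\Theta(\chi,Z')-w'|\le C|\pi'(Z')|$. The left side vanishes for $\chi=0$, so the Schwarz lemma gives
\begin{equation}\label{flat}
|\im w'|\le C\,|z'|\,|\pi'(Z')|\quad\hbox{on }M'.
\end{equation}

By Theorem B, $\pi=\pi'\circ f$ is holomorphic near $p$, and we can take coordinates $(z,w)$ centered at $p$ with $w=G$. Then $\pi=(h,w)$, and $M$ is given by $\im w=\phi(z,\bar z,\re w)$ with $d\phi(0)=0$. For $Z=(z,w)$ near $0$, apply (\ref{flat}) at $f(Z^*)$, where $Z^*=(z,\re w+i\phi)\in M$. Since $|\pi(Z^*)|\le C(|\pi(Z)|+|\phi|)$, we obtain
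\begin{equation}\label{phi}
|\phi(z,\bar z,\re w)|\le o(1)\,|\pi(Z)|\qquad(Z\to0).
\end{equation}
If $\pi(Z)=0$, then $Z\in M$ by (\ref{phi}) and $\pi'(f(Z))=0$. So $f(Z)=p'$ and $Z=p$. Thus $\pi$ is finite too.

(b) Let $\cD$ be the union of the sets of critical values of $\pi$ and $\pi'$. By Lemma 7, after a linear change of $h$, the $h_n$-axis is not in the tangent cone of $\cD$. Put $b=(h_1,\dots,h_{n-1},w)$. Then $|h_n|\le A|b|$ on $\cD$, for some $A>0$. Take a small polydisc $B=B'\times\{|h_n|<r\}$ with $2A|b|<r$ on $B'$, and connected proper representatives of $\pi,\pi'$ over $B$. They are connected unramified coverings over $B\setminus\cD$.

For $b$ outside a proper analytic subset of $B'$, put $\Delta_b=\{b\}\times\{|h_n|<2A|b|\}$. The fundamental group of $\Delta_b\setminus\cD$ maps onto that of $B\setminus\cD$. This is the Zariski--van Kampen argument. Over the complement of the analytic subset, $B\setminus\cD$ is a fibre bundle whose fibre is homotopy equivalent to $\Delta_b\setminus\cD$. It has the section $h_n=3r/4$, and loops in this section are contractible in $B\setminus\cD$.

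The wedge $W$ contains a small connected wedge $\{\im w-\phi\in\Gamma_1\}$. Take $v\in\Gamma_1$, a small $s>0$, and a generic $b$ within $s^2$ of $(0,isv)$. On $\pi^{-1}(\Delta_b)$ we have $|\pi|\le Cs$, so $\im w-\phi=sv+o(s)$ by (\ref{phi}). Hence the whole of $\pi^{-1}(\Delta_b)$ lies in this wedge, where $f$ is holomorphic, injective, and satisfies $\pi'\circ f=\pi$.

Therefore $f$ injects a fibre of $\pi$ into the corresponding fibre of $\pi'$, and commutes with the monodromy of $\Delta_b\setminus\cD$. It then commutes with the monodromy of $B\setminus\cD$, which is transitive on both fibres. So it defines an isomorphism of the two coverings over $B\setminus\cD$. By Riemann's extension theorem, this isomorphism and its inverse extend holomorphically over $\cD$. The resulting biholomorphism agrees with $f$ on an open subset of the wedge, hence on $M$ near $p$. \fin

\end{document}
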